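\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Weil--Petersson geodesics on moduli spaces]{Weil--Petersson geodesics on moduli spaces: singularity and dimension drop}
\author{Claude}
\date{Autonomous unpublished manuscript}

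\begin{abstract}
A Weil--Petersson (WP) geodesic ray with a random initial direction converges to a point of Thurston's sphere $\PML$. For every moduli space and almost every base-point, we prove that the law of this point is singular with respect to Lebesgue measure. More strongly, it is carried by a set of less than full Hausdorff dimension.

We bound the dimension from both sides in terms of the Liouville entropy $h$ of the WP flow and the Teichm\"uller speed $\Lambda$ of a typical WP geodesic. On the modular surface the two bounds agree. For closed surfaces of genus $g$ we show that $h$ has order $\sqrt g$ and $\Lambda$ has order $1/\sqrt g$, so that the dimension has order $g$. The method also gives a dimension drop for random walks on mapping class groups with finite first moment.
\end{abstract}

\maketitle

\section{Introduction}

We study random Weil--Petersson geodesics on the moduli space of a surface of finite type, and compare them with random Teichm\"uller geodesics. Each kind of randomness gives a measure on Thurston's boundary. For the modular surface, Gadre \cite{Gad20} proved that the two measures are singular, and he raised the problem of passing between the two kinds of geodesic in higher complexity. We prove singularity for all moduli spaces, in the stronger form of a drop in Hausdorff dimension, and we estimate the dimension.

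To state the results, let $S$ have genus $g$ and $p$ punctures, and suppose that its Teichm\"uller space $\T$ has real dimension
\[
d=6g-6+2p\ge 2 .
\]
Let $\Gamma$ be the group of isometries of $\T$ induced by the mapping class group, and let $\M=\T/\Gamma$. Write $d_T$ for the Teichm\"uller metric, half the logarithm of the least dilatation, and fix $o\in\T$. We call a measured lamination \emph{uniquely ergodic} if its support is minimal, is filling, and carries one transverse measure up to scale.

Let $\gamma_v$ be the WP geodesic with unit initial vector $v$, let $\varphi_t$ be the WP flow, and let $m$ be the Liouville probability measure on $T^1\M$. Burns, Masur and Wilkinson \cite{BMW} proved that the flow is Bernoulli and that the entropy $h$ of $\varphi_1$ with respect to $m$ is positive and finite.

Our starting point is the following correspondence.

\begin{theorem}\label{t.fellow}
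There is a constant $\Lambda\in(0,\infty)$ such that almost every $v$ has the following properties.
\begin{enumerate}
\item As $t\to-\infty$ and $t\to+\infty$, the geodesic $\gamma_v(t)$ converges in Thurston's compactification to distinct uniquely ergodic laminations $\zeta(v)$ and $\xi(v)$.
\item The Teichm\"uller geodesic $G_v$ from $\zeta(v)$ to $\xi(v)$ satisfies $d_T(\gamma_v(t),G_v(\Lambda t))=o(t)$ as $t\to+\infty$.
\item For each $\eta>0$ there is $R$, independent of $v$, such that for a set of times $t$ of density at least $1-\eta$ the point $\gamma_v(t)$ is within Teichm\"uller distance $R$ of both $\Gamma o$ and $G_v$.
\end{enumerate}
\end{theorem}

We regard this theorem as due to Hamenst\"adt \cite{Ham}, who showed that, up to a measurable change of time, $m$ comes from a finite invariant measure for the Teichm\"uller flow. We include a short proof because we need the change of time explicitly. The new results concern the measure obtained in this way.

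\subsection{The sphere map:}
By Fubini's theorem, for almost every $X\in\T$ the map $v\mapsto\xi(v)$ is defined almost everywhere on the WP unit sphere $T^1_X\T$. It takes the place of the circle map of \cite{Gad20}. Let $\nu_X$ be the image under this map of the round probability measure.

The sphere $\PML$ is piecewise linear of dimension $d-1$, so it has a Lebesgue measure class and a notion of Hausdorff dimension. For a probability measure $\nu$ on it, put
\[
\dim_*\nu=\inf\{\dim_H Y:\nu(Y)>0\},\qquad \dim^*\nu=\inf\{\dim_H Y:\nu(Y)=1\}.
\]
Our main result is the following.

\begin{theorem}\label{t.main}
For every $S$ with $d\ge2$ we have $h<d\Lambda$. For almost every $X\in\T$,
\[
\frac{h}{2\Lambda}\ \le\ \dim_*\nu_X\ \le\ \dim^*\nu_X\ \le\ \frac{h}{2\Lambda}+\frac{d-2}{2}\ <\ d-1 .
\]
In particular, $\nu_X$ is singular with respect to Lebesgue measure.
\end{theorem}

So the Liouville measure never corresponds to the Masur--Veech measure. On the modular surface $d=2$, and the measure of \cite{Gad20} has dimension exactly $h/2\Lambda<1$.

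\subsection{Large genus:}
We also find the order of growth of all these quantities. We normalise the WP norm of a harmonic Beltrami differential to be its $L^2$ norm for hyperbolic area.

\begin{theorem}\label{t.genus}
There are universal constants $c,C>0$ such that for closed surfaces of genus $g\ge2$,
\[
c\sqrt g\le h\le C\sqrt g,\qquad \frac{c}{\sqrt g}\le\Lambda\le\frac{C}{\sqrt g},
\]
and $cg\le\dim_*\nu_X\le\dim^*\nu_X<6g-7$ for almost every $X$.
\end{theorem}

We know of no earlier determination of the growth of $h$ with the genus.

\subsection{Random walks:}
Let $\mu$ be a probability measure on $\Gamma$ whose support generates a non-elementary subgroup. The random walk driven by $\mu$ has a hitting measure $\nu_\mu$ on $\PML$ \cite{KM}. Gadre, Maher and Tiozzo \cite{GMT} proved that $\nu_\mu$ is singular when $\mu$ has finite first moment in the word metric and its support generates a non-elementary subgroup as a semigroup. Our argument strengthens this.

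\begin{theorem}\label{t.walk}
Suppose that $\mu$ has finite first moment in the word metric. Then the conclusions of Theorem \ref{t.main} hold for $\nu_\mu$, with $h$ the asymptotic entropy of the walk and $\Lambda$ its Teichm\"uller drift.
\end{theorem}

By work of Eskin and Rafi \cite{ER}, a moment condition in the Teichm\"uller metric would not suffice.

\subsection{The method and earlier work:}
The proof in \cite{Gad20} compares winding numbers about the cusp, using \cite{GM}. We replace winding by word length in $\Gamma$. It grows at most linearly along a typical WP geodesic, but faster than linearly along a Lebesgue typical Teichm\"uller geodesic \cite{GMT,Gad17}. With Theorem \ref{t.fellow}, this already gives singularity.

A drop in dimension needs an exponential saving in the number of mapping classes that a WP geodesic can visit. We first show that a vanishing proportion of the lattice points in a large Teichm\"uller ball have linear word length. We then cut the geodesic into blocks of equal Teichm\"uller length and collect this saving in half of the blocks. The passage from a small saving to an exponential one is in the spirit of Bowen's uniqueness argument for equilibrium states \cite{Bow}.

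Comparing dimension with entropy over drift is classical in hyperbolic spaces; see \cite{LeP,Tan}. The action on $\PML$ is not conformal when $d>2$, which accounts for the distance between our two bounds. Theorem \ref{t.genus} uses the entropy inequality of Osserman and Sarnak \cite{OS} and Mirzakhani's estimates for random surfaces \cite{Mir}.

We do not treat every base-point, we do not find the exact dimension when $d>2$, and we do not decide whether $h/d\Lambda$ stays away from $1$ as $g\to\infty$.

\section{Fellow traveling in the thick part}\label{s.fellow}

We write $\|f\|$ for the word length of $f\in\Gamma$ in a fixed finite generating set, and $\tau(f)=d_T(o,fo)$. Until Section \ref{s.genus}, constants may depend on $S$, $o$ and the generators. Note that $\tau(f)\le C\|f\|$.

\subsection{The metrics in model co-ordinates:}
The Deligne--Mumford compactification of $\M$ is covered by finitely many small orbifold charts with holomorphic co-ordinates $(t_1,\dots,t_k,s)$, in which the boundary is $\{t_1\cdots t_k=0\}$. We take charts that extend to slightly larger ones. Put $L_j=-\log|t_j|\ge1$. By Masur's expansion \cite{Mas76,Wol03}, the WP metric is uniformly comparable on each chart to
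\begin{equation}\label{e.model}
\sum_j\frac{|dt_j|^2}{|t_j|^2L_j^3}+|ds|^2 .
\end{equation}

The real oriented blow-up of the boundary is a compact orbifold with corners, with co-ordinates $(|t_j|,\arg t_j,s)$. Its universal cover is a bordification of $\T$ on which $\Gamma$ acts properly and cocompactly \cite[Chapter XV]{ACG}. Fix a smooth invariant Riemannian metric on this bordification, with norm $\|\cdot\|_0$ and distance $d_0$. By the \v{S}varc--Milnor lemma,
\begin{equation}\label{e.svarc}
\|f\|\le C\,d_0(o,fo)+C .
\end{equation}
Write $\|\cdot\|_T$ for the Teichm\"uller norm.

\begin{lemma}\label{l.integrable}
The function $v\mapsto\|v\|_0+\|v\|_T$ is $m$-integrable.
\end{lemma}

\begin{proof}
On a chart both norms are at most $C(\sum_j|dt_j/t_j|+|ds|)$. For $\|\cdot\|_0$ this is clear. For $\|\cdot\|_T$ it holds because the Teichm\"uller metric is the Kobayashi metric \cite{Roy}, and so is at most the Kobayashi metric of the larger punctured chart. By \eqref{e.model}, a WP unit vector therefore has $\|v\|_0+\|v\|_T\le C(1+\sum_jL_j^{3/2})$. The WP volume is comparable to $\prod_jL_j^{-3}\,dL_j\,d\arg t_j$ times Lebesgue measure in $s$. Finally, $\int_1^\infty L^{3/2-3}\,dL<\infty$.
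\end{proof}

The next lemma is well known. It was used for sublinear tracking by Tiozzo \cite{Tio}.

\begin{lemma}\label{l.cobound}
Let $\theta$ be an ergodic probability preserving map and $u$ a finite measurable function. If the negative part of $w=u\circ\theta-u$ is integrable, then $\int w=0$ and $u\circ\theta^n=o(n)$ almost everywhere.
\end{lemma}

\begin{proof}
By the ergodic theorem, $u\circ\theta^n/n\to\int w\in(-\infty,\infty]$. Almost every orbit returns infinitely often to a set on which $u$ is bounded, so the limit is zero.
\end{proof}

\subsection{Laminations:}
We identify measured laminations and measured foliations. Let $\ell_X(\lambda)$ be the hyperbolic length of $\lambda\in\ML$, and let $E_X(\lambda)$ be the square root of its extremal length. We use the standard inequalities \cite{Ker,Wol79,Min}
\begin{equation}\label{e.standard}
E_X\le e^{d_T(X,Y)}E_Y,\qquad \ell_X\le e^{2d_T(X,Y)}\ell_Y,\qquad i(\lambda,\lambda')\le E_X(\lambda)E_X(\lambda').
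\end{equation}

Two laminations $\zeta,\xi$ \emph{bind} if $i(\zeta,\lambda)+i(\xi,\lambda)>0$ for all $\lambda\ne0$. This is an open condition. A binding pair is the pair of horizontal and vertical laminations of a unique quadratic differential, which depends continuously on the pair \cite{GaM}. We write $Y(\zeta,\xi)\in\T$ for its underlying surface. Let $G$ be the Teichm\"uller geodesic that it defines, with $G(0)=Y(\zeta,\xi)$. Then
\begin{equation}\label{e.along}
E_{G(s)}(\zeta)=e^{s}\,i(\zeta,\xi)^{1/2},\qquad E_{G(s)}(\xi)=e^{-s}\,i(\zeta,\xi)^{1/2}.
\end{equation}
In particular the last inequality in \eqref{e.standard} is an equality for $\zeta,\xi$ at every point of $G$.

The length of a measured lamination is strictly convex along WP geodesics \cite{Wol08}. We need two results of Brock, Masur and Minsky on recurrent WP rays, that is, rays that return to a compact part of $\M$ at arbitrarily large times.
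\begin{itemize}
\item There are non-zero measured laminations of bounded length along a recurrent ray. They all have the same support, the ending lamination, which is minimal and filling \cite[Section 2 and Proposition 4.4]{BMM}.
\item Recurrent rays with the same ending lamination are asymptotic \cite[Theorem 1.1]{BMM}.
\end{itemize}

\subsection*{Proof of Theorem \ref{t.fellow}:}
Let $\Omega$ be the set of $v$ for which $\gamma_v$ is bi-infinite and recurrent in both directions. It has full measure \cite{BMM}. For $v\in\Omega$, let $B^+(v)$ and $B^-(v)$ be the sets of projective laminations of bounded length along the forward and backward rays. By convexity, bounded length means non-increasing length. So the non-empty sets $B^\pm(v)$ are compact, and their graphs are closed in $\Omega\times\PML$. The two halves of $\gamma_v$ are not asymptotic, so their ending laminations differ. Hence every pair in $B^-(v)\times B^+(v)$ binds.

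Represent such a pair by laminations $\zeta,\xi$ of length one at $\gamma_v(0)$. Let $\Delta(v)$ be the maximum of $d_T(\gamma_v(0),Y(\zeta,\xi))$ over all pairs. By compactness, $\Delta$ is finite and upper semi-continuous, and it is $\Gamma$-invariant.

Fix one pair, let $G$ be its geodesic, and put
\begin{equation}\label{e.time}
\sigma(v,t)=\frac12\log\frac{\ell_{\gamma_v(t)}(\zeta)}{\ell_{\gamma_v(t)}(\xi)} .
\end{equation}
This is strictly increasing in $t$, by strict convexity. By \eqref{e.along}, rescaling the pair to have length one at $\gamma_v(t)$ moves $Y(\zeta,\xi)$ to $G(\sigma(v,t))$. Thus
\[
d_T\big(\gamma_v(t),G(\sigma(v,t))\big)\le\Delta(\varphi_tv).
\]
By Poincar\'e recurrence, for almost every $v$ there are times $t_n\to\infty$ at which $\Delta(\varphi_{t_n}v)$ and $d_T(\gamma_v(t_n),\Gamma o)$ stay bounded. The points $\gamma_v(t_n)$ leave every compact set, so $\sigma(v,t_n)\to\infty$. Hence $G$ is recurrent, and $\xi$ is uniquely ergodic by Masur's criterion \cite{Mas92}. It follows that $B^+(v)$ is a single point $\xi(v)$. Likewise $B^-(v)$ is a single point $\zeta(v)$. Any limit of $\gamma_v(t)$ in $\PML$ as $t\to+\infty$ has zero intersection with $\xi(v)$, since the length of $\xi(v)$ is bounded. So that limit is $\xi(v)$. The same holds as $t\to-\infty$, which proves (1).

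Now write $G_v$ for $G$. We have shown that
\begin{equation}\label{e.conj}
G_{\varphi_tv}(s)=G_v(s+\sigma(v,t)).
\end{equation}
Let $L(v)$ be the Teichm\"uller length of $\gamma_v[0,1]$, which is integrable by Lemma \ref{l.integrable}. By \eqref{e.standard}, $0<\sigma(v,1)\le2L(v)$. We define
\[
\Lambda=\int\sigma(v,1)\,dm\in(0,\infty).
\]
Then $\sigma(v,n)/n\to\Lambda$ almost everywhere. Since $\Delta(v)=d_T(\gamma_v(0),G_v(0))$, we have $|\Delta\circ\varphi_1-\Delta|\le3L$. Lemma \ref{l.cobound} gives $\Delta(\varphi_nv)=o(n)$, and also $L(\varphi_nv)=o(n)$ by integrability. This proves (2). Statement (3) is the ergodic theorem for the set where $\Delta(v)\le R$ and $d_T(\gamma_v(0),\Gamma o)\le R$. \qed

\section{Lattice points of linear word length}\label{s.count}

\subsection{Co-ordinates on the sphere:}
Dehn--Thurston co-ordinates identify $\ML$ with $(\mathbb{R}^2/\pm1)^{d/2}$. Doubling the angle in each factor, we identify it homogeneously with $\mathbb{R}^d$, and we write $|\cdot|$ for the Euclidean norm. Thurston's $\Gamma$-invariant measure $\vol$ is a multiple of Lebesgue measure, and we normalise it so that $\vol\{E_o\le1\}=1$.

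Intersection numbers are Lipschitz in these co-ordinates \cite{Ree,LS}: for every simple closed curve $\alpha$ we have $|i(\lambda,\alpha)-i(\lambda',\alpha)|\le C|\alpha|\,|\lambda-\lambda'|$. Hence the metric
\[
\rho(\lambda,\lambda')=\sup_\alpha\frac{|i(\lambda,\alpha)-i(\lambda',\alpha)|}{E_o(\alpha)}
\]
satisfies $\rho(\lambda,\lambda')\le C|\lambda-\lambda'|$, and it defines the usual topology on compact sets. By \eqref{e.standard} and \eqref{e.along}, $E_o(\lambda)=\sup_\alpha i(\lambda,\alpha)/E_o(\alpha)$. So for $f\in\Gamma$,
\begin{equation}\label{e.lip}
|E_{fo}(\lambda)-E_{fo}(\lambda')|\le\rho(f^{-1}\lambda,f^{-1}\lambda')\le e^{\tau(f)}\rho(\lambda,\lambda')\le Ce^{\tau(f)}|\lambda-\lambda'| .
\end{equation}

In particular $E_o$ is Lipschitz, so $P=\{E_o=1\}$ is bi-Lipschitz to the round sphere. We identify $\PML$ with $P$. Define the probability measure $\Leb$ on $P$ by
\[
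\Leb(Y)=\vol\{t\xi:\xi\in Y,\ 0\le t\le1\}.
\]
A ball of radius $r\le1$ has measure comparable to $r^{d-1}$. Almost every lamination is uniquely ergodic \cite{Mas82,Vee}.

\begin{lemma}\label{l.pass}
Let $\cC\subset P$ be a compact set of uniquely ergodic laminations, and let $a>0$. There are $\rho_1,R_1>0$ with the following property. If $\zeta,\xi\in P$ satisfy $i(\zeta,\xi)\ge a$ and $\rho(\xi,\cC)\le\rho_1$, then they bind and $d_T(o,Y(\zeta,\xi))\le R_1$.
\end{lemma}

\begin{proof}
If $\xi\in\cC$, then only multiples of $\xi$ have zero intersection with $\xi$. So the pairs with $\xi\in\cC$ and $i(\zeta,\xi)\ge a$ form a compact set of binding pairs. Binding is an open condition and $Y(\zeta,\xi)$ is continuous.
\end{proof}

\subsection{Counting:}
Let $r_\xi$ be the Teichm\"uller ray from $o$ with vertical lamination $\xi$. The following is a form of Sullivan's shadow lemma; compare \cite{Yan}.

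\begin{lemma}\label{l.shadow}
There is $R_0$ such that for every $f\in\Gamma$,
\[
\Leb\{\xi: d_T(r_\xi(\tau(f)),fo)\le R_0\}\ge\tfrac12e^{-d\tau(f)} .
\]
\end{lemma}

\begin{proof}
Fix a compact set $\cC\subset P$ of uniquely ergodic laminations with $\Leb(\cC)\ge3/4$. For each $\eta\in P$ the set $\{i(\cdot,\eta)=0\}$ is null. By compactness, there is $a\in(0,1)$ such that $\cC_\eta=\{\xi\in\cC:i(\xi,\eta)\ge a\}$ has measure at least $1/2$ for all $\eta\in P$.

Put $T=\tau(f)$ and $X=f^{-1}o$. Let $\eta\in P$ be the vertical lamination of the geodesic from $o$ to $X$, so that $E_X(\eta)=e^{-T}$. For $\xi\in\cC_\eta$, \eqref{e.standard} gives
\[
ae^T\le E_X(\xi)\le e^T .
\]
Consider the geodesic through $X$ with vertical lamination $\xi$, and let $\zeta\in P$ be its horizontal lamination. Then $i(\zeta,\xi)=E_X(\zeta)E_X(\xi)\ge e^{-T}\cdot ae^T=a$. By Lemma \ref{l.pass}, the geodesic contains a point within $R_1$ of $o$. At that point $E(\xi)\in[e^{-R_1},e^{R_1}]$, so by \eqref{e.along} its signed distance from $X$ differs from $T$ by at most $R_1+\log(1/a)$. Applying $f$, we get
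\[
d_T(r_{f\xi}(T),fo)\le R_0:=2R_1+\log(1/a).
\]
The set $\{t\xi:\xi\in\cC_\eta,\ 0\le t\le e^{-T}\}$ has volume at least $e^{-dT}/2$. Its image under $f$ has the same volume and lies in $\{E_o\le1\}$. The lemma follows.
\end{proof}

We use the following theorem from \cite{GMT}; see also the introduction of \cite{Gad17}, which gives a lower bound of order $t\log t$ for the word length.
\begin{quote}
For $\Leb$-almost every $\xi$, if $t_n\to\infty$ and $d_T(r_\xi(t_n),f_no)$ is bounded, then $\|f_n\|/t_n\to\infty$.
\end{quote}

\begin{proposition}\label{p.count}
We have $\#\{f:\tau(f)\le T\}\le Ce^{dT}$. For every $K>0$,
\[
\#\{f:\tau(f)\le T,\ \|f\|\le KT\}=o(e^{dT})\qquad\text{as }T\to\infty .
\]
\end{proposition}

The first bound is also a consequence of \cite{ABEM}.

\begin{proof}
If $t-1<\tau(f)\le t$, then the set $\{\xi:d_T(r_\xi(t),fo)\le R_0+1\}$ has measure at least $e^{-dt}/2$. By properness, each $\xi$ lies in boundedly many of these sets. So there are at most $Ce^{dt}$ such $f$, and summing gives the first bound.

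For the same reason, the number of such $f$ with $\|f\|\le2Kt$ is at most $Ce^{dt}\Leb(Y_t)$. Here $Y_t$ is the set of $\xi$ for which $r_\xi(t)$ is within $R_0+1$ of some $fo$ with $\|f\|\le2Kt$. By the theorem just quoted, $\Leb(Y_t)\to0$. Sum over the shells with $T/2\le t\le T$, and use the first bound for the remaining elements.
\end{proof}

\subsection{Covering:}
For $A\subset\Gamma$, let $\mathcal{L}(A)$ be the set of $\xi\in P$ with the following property: for some $b$, there are infinitely many $f\in A$ with $E_{fo}(\xi)\le be^{-\tau(f)}$.

\begin{lemma}\label{l.cover}
If $\sum_{f\in A}e^{-a\tau(f)}<\infty$ for some $a>0$, then $\dim_H\mathcal{L}(A)\le(a+d-2)/2$.
\end{lemma}

\begin{proof}
It is enough to treat a fixed $b$. Let $f\in A$ and $r=e^{-2\tau(f)}$. Take a maximal $r$-separated subset of $\{\xi\in P:E_{fo}(\xi)\le be^{-\tau(f)}\}$. The balls of radius $r/2$ about its points are disjoint. By \eqref{e.lip}, they lie in $\{E_{fo}\le(b+C)e^{-\tau(f)}\}$. This subset of $\ML$ has volume $(b+C)^de^{-d\tau(f)}$, by invariance. So there are $O(e^{-d\tau(f)}r^{1-d})$ points.

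The balls of radius $r$ about these points cover the set attached to $f$. With $\beta=(a+d-2)/2$, the sum of the $\beta$-th powers of their radii is
\[
O\big(e^{-d\tau(f)}r^{1-d+\beta}\big)=O\big(e^{-a\tau(f)}\big).
\]
This is summable over $A$. So the points lying in infinitely many of the sets have zero $\beta$-dimensional Hausdorff measure.
\end{proof}

\section{Entropy and dimension}\label{s.entropy}

\subsection{Tracked cocycles:}
WP geodesics and random walks both fit the following setting. Let $\theta$ be an ergodic transformation of a probability space $Z$. A \emph{tracked cocycle} consists of measurable maps $c:Z\to\Gamma$ and $\sigma:Z\to\mathbb{R}$, and a measurable family of unit speed Teichm\"uller geodesics $G_z$ with uniquely ergodic vertical laminations $\xi(z)\in P$. We require
\[
c(z)\,G_{\theta z}(s)=G_z(s+\sigma(z)),\qquad \|c\|,\sigma\in L^1,\qquad \Lambda:=\int\sigma>0 .
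\]
Put
\[
f_n=c(z)c(\theta z)\cdots c(\theta^{n-1}z),\qquad \sigma_n=\sum_{k<n}\sigma(\theta^kz),\qquad D(z)=d_T(o,G_z(0)).
\]
Then $D(\theta^nz)=d_T(f_no,G_z(\sigma_n))$, and $|D\circ\theta-D|\le\tau(c)+|\sigma|$. By Lemma \ref{l.cobound}, $D(\theta^nz)=o(n)$ almost everywhere.

Fix $R$ and a compact set $\cC\subset P$ of uniquely ergodic laminations, both so large that
\[
Z_*=\{D+|\sigma|\le R,\ \xi\in\cC\}\qquad\text{satisfies}\qquad\int_{Z\setminus Z_*}|\sigma|<\Lambda/10 .
\]
In particular $Z_*$ has positive measure. Call $n$ \emph{good} for $z$ if $\theta^nz\in Z_*$. Call $z$ \emph{generic} if $D(\theta^nz)=o(n)$ and the ergodic averages of $\sigma$, $\|c\|$, $1_{Z_*}$ and $|\sigma|1_{Z\setminus Z_*}$ converge to their integrals.

Almost every point is generic. A generic point satisfies $\tau(f_n)/n\to\Lambda$. For large good $n$, it also satisfies
\begin{equation}\label{e.good}
|\tau(f_n)-\sigma_n|\le D(z)+R,\qquad |\log E_{f_no}(\xi(z))+\sigma_n|\le D(z)+R,
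\end{equation}
by \eqref{e.standard} and \eqref{e.along}.

The next proposition gives the exponential saving.

\begin{proposition}\label{p.sparse}
There are $\delta\in(0,1)$ and $A\subset\Gamma$ with $\sum_{f\in A}e^{-(d-\delta)\tau(f)}<\infty$, such that for every generic $z$ we have $f_n\in A$ for infinitely many $n$.
\end{proposition}

\begin{proof}
We first pass to Teichm\"uller time. For generic $z$ and $s\ge0$, let $n(s)$ be the least $n\ge0$ with $\sigma_{n+1}>s$. Then $\sigma_{n(s)}\le s<\sigma_{n(s)+1}$. The function $n(s)$ is non-decreasing, and $n(s)/s\to1/\Lambda$.

Call $s$ good if $n(s)$ is good, and bad otherwise. If $s$ is good, then
\[
d_T(G_z(s),f_{n(s)}o)\le R .
\]
The bad times in $[0,L]$ have measure at most the sum of $|\sigma(\theta^nz)|$ over the $n\le n(L)$ that are not good. This is at most $L/10$ for large $L$. Put
\[
W(s)=\sum_{k<n(s)}\|c(\theta^kz)\|,\qquad K=1+\frac1\Lambda\int\|c\| .
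\]
Then $W$ is non-decreasing, and $W(s)\le Ks$ for large $s$.

Fix $T>1$, to be chosen below, and let $N\ge\max(5,D(z))$ be large. By averaging, there is $u\in[0,T)$ such that at most $N/10$ of the times $s_j=u+jT$, $0\le j<N$, are bad. Call the step from $s_j$ to $s_{j+1}$ \emph{cheap} if both ends are good and $W(s_{j+1})-W(s_j)\le10KT$. At most $N/5$ steps have a bad end, and at most $N/10$ steps increase $W$ by more than $10KT$. So at least $N/2$ of the $N-1$ steps are cheap.

Let $j_0<\dots<j_k=l$ be the indices of the good times. Write $f_{n(s_l)}=x_0x_1\cdots x_k$, where $x_0\cdots x_i=f_{n(s_{j_i})}$ for each $i$. Then:
\begin{enumerate}
\item[(i)] $\tau(x_0)\le(j_0+1)T+R+N$, and $\tau(x_i)\le(j_i-j_{i-1})T+2R$ for $i\ge1$;
\item[(ii)] at least $N/2$ indices $i\ge1$ have $j_i-j_{i-1}=1$ and $\|x_i\|\le10KT$;
\item[(iii)] $\tau(x_0\cdots x_k)\ge lT-R-N$.
\end{enumerate}
Let $A_{N,l}$ be the set of all products that satisfy (i)--(iii) for some $0\le j_0<\dots<j_k=l$. Let $A$ be the union of these sets over all $l<N$ and all $N$. It does not depend on $z$. In the construction above $l\ge N/2$, so $n(s_l)\to\infty$ with $N$. Hence $f_n\in A$ infinitely often.

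It remains to count. There are at most $4^N$ ways to choose the $j_i$ and the indices in (ii). By Proposition \ref{p.count}, a factor as in (ii) takes at most $\eta(T)e^{dT}$ values, where $\eta(T)\to0$. We take $T$ so large that $\eta(T)\le1$. Any other factor with $i\ge1$ takes at most $Ce^{2dR}e^{d(j_i-j_{i-1})T}$ values, and $x_0$ takes at most $Ce^{d(R+N)}e^{d(j_0+1)T}$ values. Therefore
\[
\#A_{N,l}\le C_1^N\,\eta(T)^{N/2}\,e^{d(l+1)T},
\]
where $C_1$ \emph{does not depend on $T$}. Put $\delta=1/T$. By (iii),
\[
\sum_{f\in A_{N,l}}e^{-(d-\delta)\tau(f)}\le e^{d(T+R)}\big(C_1e^{d+1}\eta(T)^{1/2}\big)^N .
\]
Choose $T$ so that the bracket is at most $1/2$. The sum over $l<N$ and over $N$ then converges.
\end{proof}

\subsection{The dimension bounds:}
We allow the starting point to be chosen by a second measure. For WP geodesics this will be the round measure on a unit sphere.

\begin{theorem}\label{t.cocycle}
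Let $\bQ$ be a probability measure on $Z$ that is carried by the generic points, and let $h\ge0$. Suppose that for every $\eps>0$ there are sets $B_n\subset\Gamma$, measurable sets $Z_n\subset Z$ and a constant $C$ such that
\begin{enumerate}
\item[(a)] $\#B_n\le e^{(h+\eps)n}$;
\item[(b)] $\bQ(Z_n\cap\{f_n=f\})\le Ce^{-(h-\eps)n}$ for all $n$ and all $f\in\Gamma$;
\item[(c)] for $\bQ$-almost every $z$, we have $f_n\in B_n$ and $z\in Z_n$ for all large $n$.
\end{enumerate}
Then $h<d\Lambda$, and the measure $\nu=\xi_*\bQ$ satisfies
\[
\frac{h}{2\Lambda}\le\dim_*\nu\le\dim^*\nu\le\frac{h}{2\Lambda}+\frac{d-2}{2}<d-1 .
\]
\end{theorem}

\begin{proof}
Throughout, $0<\eps<\Lambda$.

\emph{The strict inequality.} Take $A$ and $\delta$ from Proposition \ref{p.sparse}. The set $A$ has $O(e^{(d-\delta)(\Lambda+\eps)n})$ elements with $\tau\le(\Lambda+\eps)n$. Almost surely there are infinitely many $n$ for which $f_n$ is one of them and $z\in Z_n$. By (b) and the Borel--Cantelli lemma, $h-\eps\le(d-\delta)(\Lambda+\eps)$. Hence $h\le(d-\delta)\Lambda$.

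\emph{The upper bound.} Let $A_\eps=\bigcup_n\{f\in B_n:\tau(f)\ge(\Lambda-\eps)n\}$. By (a), the series $\sum_{f\in A_\eps}e^{-a\tau(f)}$ converges for $a>(h+\eps)/(\Lambda-\eps)$. By (c) and \eqref{e.good}, $\xi(z)\in\mathcal{L}(A_\eps)$ almost surely. Apply Lemma \ref{l.cover} and let $\eps\to0$. The resulting bound is less than $d-1$ because $h/\Lambda<d$.

\emph{The lower bound.} Let $Y\subset P$ be a Borel set with $\nu(Y)>0$. Choose $n_0$ and a set $Z'\subset\xi^{-1}(Y)$ of generic points, with $\bQ(Z')>0$, such that for $z\in Z'$ and $n\ge n_0$,
\[
D(z)\le n_0,\qquad z\in Z_n,\qquad |\sigma_n-\Lambda n|\le\eps n,\qquad D(\theta^nz)\le\eps n .
\]
Implied constants may now depend on $n_0$, $R$ and $\cC$. Put $r_n=e^{-2(\Lambda+2\eps)n}$.

Fix $z\in Z'$ and a large $n$ that is good for $z$. Write $f=f_n(z)$, $T=\sigma_n(z)$ and $\xi=\xi(z)$. By \eqref{e.good}, $\tau(f)=T+O(1)$ and $E_{fo}(\xi)\asymp e^{-T}$. Suppose that $z'\in Z'$ and that $\xi'=\xi(z')$ satisfies $|\xi'-\xi|\le r_n$. We claim that
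\begin{equation}\label{e.close}
d_T(fo,f_n(z')o)\le3\eps n+O(1).
\end{equation}

By \eqref{e.lip}, $\rho(f^{-1}\xi,f^{-1}\xi')=O(e^{-T}e^{-2\eps n})$. Hence $E_{fo}(\xi')\asymp e^{-T}$. Moreover, the representative of $f^{-1}\xi'$ in $P$ is within $\rho$-distance $O(e^{-2\eps n})$ of the representative of $f^{-1}\xi$, which is $\xi(\theta^nz)\in\cC$.

Let $\zeta'\in P$ be the horizontal lamination of $G_{z'}$. Since $D(z')\le n_0$, we have $i(\zeta',\xi')\ge e^{-2n_0}$. The representatives of $f^{-1}\zeta'$ and $f^{-1}\xi'$ in $P$ therefore have intersection number
\[
\frac{i(\zeta',\xi')}{E_{fo}(\zeta')E_{fo}(\xi')}\ge\frac{e^{-2n_0}}{e^{\tau(f)}E_{fo}(\xi')},
\]
which is bounded away from zero. By Lemma \ref{l.pass}, some point $G_{z'}(s)$ is at bounded distance from $fo$. Then $e^{-s}\asymp E_{fo}(\xi')\asymp e^{-T}$, so $s=T+O(1)$. Finally $|T-\sigma_n(z')|\le2\eps n$ and $D(\theta^nz')\le\eps n$, which proves \eqref{e.close}.

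By \eqref{e.close} and Proposition \ref{p.count}, $f_n(z')$ takes $O(e^{3d\eps n})$ values. Let $\nu'$ be the image under $\xi$ of the restriction of $\bQ$ to $Z'$. By (b),
\[
\nu'(B(\xi,r_n))=O\big(e^{-(h-\eps-3d\eps)n}\big).
\]
The good times for $z$ have positive density, so the ratio of consecutive ones tends to $1$. Hence the lower local dimension of $\nu'$ is at least $(h-\eps-3d\eps)/(2\Lambda+4\eps)$ almost everywhere. By the mass distribution principle, $\dim_HY$ is at least this number. Let $\eps\to0$.
\end{proof}

\section{Typical geodesics}\label{s.typical}

\subsection{The growth of spheres:}
Let $K_v$ be the curvature operator of the WP metric, with the sign for which Jacobi fields satisfy $Y''=K_{\gamma'}Y$. It is positive definite on $v^\perp$. Let $J(v,t)$ be the Jacobian of the polar co-ordinate map $(v,t)\mapsto\gamma_v(t)$ based at $\gamma_v(0)$.

By \cite{BMW}, the flow is non-uniformly hyperbolic and $h$ is the sum of its positive Lyapunov exponents. We recall how this gives the growth of $J$, as in the compact case \cite{FM}.

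\begin{lemma}\label{l.jacobian}
There is a measurable family of positive definite operators $U(v)$ on $v^\perp$ with $U'+U^2=K$ along almost every orbit, and $\int\tr U\,dm=h$. For almost every $v$, the function $J(v,t)$ is increasing and $\liminf_{t\to\infty}t^{-1}\log J(v,t)\ge h$.
\end{lemma}

\begin{proof}
Let $U_r(v)$ be the shape operator at $\gamma_v(0)$ of the sphere centred at $\gamma_v(-r)$. By Riccati comparison, $U_r(v)$ decreases to a limit $U(v)\ge0$, which solves the Riccati equation. If $Uw=0$ for some $w\ne0$, then $\langle Uw,w\rangle$, with $w$ parallel, would have positive derivative at a minimum. So $U>0$.

Jacobi fields with $Y'=UY$ are bounded for $t\le0$. Norms of Jacobi fields are convex, so a Jacobi field that is bounded for $t\le0$ is determined by $Y(0)$. Hence the unstable space, which has dimension $d-1$, is the graph of $U$. The logarithm of the Jacobian of $D\varphi_t$ on this graph is
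\[
\int_0^t\tr U(\varphi_sv)\,ds+u(\varphi_tv)-u(v),\qquad u=\tfrac12\log\det(I+U^2).
\]
Divide by $t$, and let $t\to\infty$ along returns to a set where $u$ is bounded. This gives $h=\int\tr U\,dm$. Finally, $\partial_t\log J(v,t)=\tr U_t(\varphi_tv)\ge\tr U(\varphi_tv)>0$, and the ergodic theorem gives the last claim.
\end{proof}

\subsection*{Proof of Theorem \ref{t.main}:}
Choose a Borel set $F\subset\T$ that meets each $\Gamma$-orbit once and is bounded in $d_0$. Up to null sets, we identify $T^1\M$ with the set $Z$ of unit vectors based in $F$. Define $c(v)$ by $\gamma_v(1)\in c(v)F$, and put $\theta v=c(v)^{-1}\varphi_1v$ and $\sigma(v)=\sigma(v,1)$.

The map $\theta$ is the time-one map of a Bernoulli flow, so it is ergodic. By \eqref{e.svarc} and Lemma \ref{l.integrable}, $\|c\|$ is integrable. By \eqref{e.conj}, the geodesics $G_v$ make this a tracked cocycle, with the constant $\Lambda$ of Theorem \ref{t.fellow}. Note that $\gamma_v(n)\in f_nF$.

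Since $\|c\|$ is integrable and $\Gamma$ grows at most exponentially, the partition of $Z$ by the value of $c$ has finite entropy. Its entropy rate is at most $h$. Given $\eps>0$, let $B_n$ be the set of products of those words $(c(v),\dots,c(\theta^{n-1}v))$ that have $m$-probability at least $e^{-(h+\eps)n}$. Then (a) of Theorem \ref{t.cocycle} holds. By the Shannon--McMillan--Breiman theorem, for $m$-almost every $v$ we have $f_n\in B_n$ for all large $n$.

For $\eps'>0$, let $Z_n$ be the set of $v$ such that $J(v,n)\ge e^{(h-\eps')n}$ and the $d_0$-length of $\gamma_v[n,n+1]$ is at most $\eps'n$. By Lemmas \ref{l.jacobian} and \ref{l.integrable}, $m$-almost every $v$ lies in $Z_n$ for all large $n$.

We need only countably many values of $\eps$ and $\eps'$. By Fubini's theorem, for almost every $X\in F$ the round probability measure $\bQ$ on $T^1_X\T$ is carried by generic points and satisfies (c).

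It remains to check (b). Suppose that $v\in Z_n$ and $f_n(v)=f$. Then $\gamma_v[n,n+1]$ lies in the $d_0$-ball of radius $\eps'n+C$ about $fo$. By \eqref{e.svarc}, this ball meets at most $Ce^{C\eps'n}$ translates of $F$, each of which has the same finite WP volume. WP geodesics between two points are unique, so polar co-ordinates at $X$ are injective. Integrating $J$ over these $v$ and over $t\in[n,n+1]$ gives
\[
\bQ(Z_n\cap\{f_n=f\})\,e^{(h-\eps')n}\le Ce^{C\eps'n}.
\]
This is (b) when $\eps'$ is small enough compared with $\eps$.

Theorem \ref{t.cocycle} now gives the result for almost every $X\in F$. It extends to almost every $X\in\T$, because $\nu_{fX}=f_*\nu_X$ and $\Gamma$ acts on $P$ by bi-Lipschitz maps. \qed

\subsection*{Proof of Theorem \ref{t.walk}:}
Let $Z=\Gamma^{\mathbb{Z}}$ with the measure $\bQ=\mu^{\mathbb{Z}}$, let $\theta$ be the shift, and let $c(z)=z_1$. By \cite{KM}, the sequences $z_1\cdots z_no$ and $z_0^{-1}\cdots z_{-n}^{-1}o$ converge almost surely to uniquely ergodic laminations $\xi(z),\zeta(z)\in P$, whose laws have no atoms. The two limits are independent, so they are almost surely distinct.

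Let $G_z$ be the geodesic from $\zeta(z)$ to $\xi(z)$ with $G_z(0)=Y(\zeta(z),\xi(z))$. By \eqref{e.along}, the cocycle identity holds with
\[
\sigma(z)=\frac12\log\frac{E_{c(z)o}(\zeta(z))}{E_{c(z)o}(\xi(z))},
\]
and $|\sigma|\le\tau(c)$ is integrable. As in Section \ref{s.entropy}, $D(\theta^nz)=o(n)$. So $|\int\sigma|$ is the Teichm\"uller drift, which is positive \cite{Tio}. If $\int\sigma$ were negative, then $E_{f_no}(\zeta(z))\to0$, and $f_no$ would converge to $\zeta(z)$. Hence we have a tracked cocycle, and $\Lambda$ is the drift.

By Shannon's theorem for random walks \cite{Der,KV}, $-n^{-1}\log\mu^{*n}(f_n)\to h$ almost surely. So Theorem \ref{t.cocycle} applies with
\[
B_n=\{f:\mu^{*n}(f)\ge e^{-(h+\eps)n}\},\qquad Z_n=\{\mu^{*n}(f_n)\le e^{-(h-\eps)n}\}. \qed
\]

\section{Large genus}\label{s.genus}

In this section $S$ is closed, $N=3g-3$, and all constants are universal. Tangent vectors at $X$ are harmonic Beltrami differentials $\beta$, with $\|\beta\|^2=\int_X|\beta|^2\,dA$. For a unitary basis $\beta_1,\dots,\beta_N$, put $\cK=\sum_j|\beta_j|^2$. This function does not depend on the basis. It satisfies $\cK(x)=\sup_{\|\beta\|=1}|\beta(x)|^2$ and $\int_X\cK\,dA=N$.

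\subsection{The entropy:}

\begin{proposition}\label{p.entropy}
We have $h\ge c\sqrt g$.
\end{proposition}

\begin{proof}
We first check that the inequality of \cite{OS} holds in this incomplete setting. The Riccati equation gives $(\log\det U)'=\tr(U^{-1}K)-\tr U$. By Lemmas \ref{l.cobound} and \ref{l.jacobian}, $\int\tr(U^{-1}K)\,dm=h$. Expanding the squared Hilbert--Schmidt norm of $U^{-1/2}K^{1/2}-U^{1/2}$ gives $\tr(U^{-1}K)+\tr U\ge2\tr K^{1/2}$. Hence
\begin{equation}\label{e.os}
h\ge\int\tr K_\beta^{1/2}\,dm(\beta).
\end{equation}

Fix a unit vector $\beta$ at $X$, and let $I$ be the complex structure. The operator $H=K_\beta+I^{-1}K_\beta I$ is complex linear, and $-\langle H\omega,\omega\rangle$ is the holomorphic bisectional curvature of $\beta$ and $\omega$. Let $\cD=2(2-\Delta_X)^{-1}$, where $\Delta_X\le0$ is the hyperbolic Laplacian. The Tromba--Wolpert formula \cite{Tro,Wol86} says that $\langle H\omega,\omega\rangle$ is a universal positive multiple of
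\[
\int_X\cD(|\beta|^2)\,|\omega|^2\,dA+\int_X\cD(\beta\bar\omega)\,\bar\beta\omega\,dA .
\]
The second term is non-negative. Also $\cD(|\beta|^2)\ge|\beta|^2/3$, by \cite[Lemma 5.1]{Wolf}. So $\langle H\omega,\omega\rangle\ge c\int_X|\beta|^2|\omega|^2\,dA$.

For non-negative operators we have $\tr(A+B)^{1/2}\le\tr A^{1/2}+\tr B^{1/2}$. This is the triangle inequality for the trace norm, applied to the column with entries $A^{1/2}$ and $B^{1/2}$. Take a unitary eigenbasis $\beta_j$ of $H$. Each $|\beta_j|^2dA$ is a probability measure, so
\[
\tr K_\beta^{1/2}\ge\tfrac12\tr H^{1/2}\ge c\sum_j\Big(\int_X|\beta|^2|\beta_j|^2\,dA\Big)^{1/2}\ge c\int_X|\beta|\,\cK\,dA .
\]
The mean of $|\beta(x)|$ over the unit sphere is at least $c(\cK(x)/N)^{1/2}$. By H\"older's inequality, the mean of $\tr K_\beta^{1/2}$ over the unit sphere is therefore at least
\[
cN^{-1/2}\int_X\cK^{3/2}\,dA\ge cN\,\big(4\pi(g-1)\big)^{-1/2}.
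\]
This holds for every $X$, and \eqref{e.os} finishes the proof.
\end{proof}

\subsection{The speed:}
Let $\Theta(\beta)$ be the supremum, over closed geodesics $\alpha$ on $X$, of the average of $|\beta|$ along $\alpha$. The first variation of length satisfies $|d\ell(\alpha)(\beta)|\le\int_\alpha|\beta|\,ds$; see \cite{Wolf}. Weighted simple curves are dense in $\ML$, so \eqref{e.time} gives $\sigma(v,1)\le\int_0^1\Theta(\varphi_tv)\,dt$. Thus
\begin{equation}\label{e.theta}
\Lambda\le\int\Theta\,dm .
\end{equation}
Bounding $\Theta(\beta)$ by $\sup|\beta|$ would lose a logarithmic factor. We avoid this by averaging over connected sets.

Fix $X$, and let $s$ be the minimum of $1$ and its systole. Choose a maximal $1$-separated set $\mathcal{N}\subset X$, and join two of its points if their distance is at most $4$. Lifting to $\mathbb{H}^2$ shows that a ball of radius $r$ contains at most $Ce^r$ points of $\mathcal{N}$. In particular this graph has bounded degree.

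A unit ball in $\mathbb{H}^2$ projects at most $C/s$ to one, by the Margulis lemma. So the mean value inequality gives
\begin{equation}\label{e.mean}
|\beta(x)|^2\le\frac Cs\int_{B(x,1)}|\beta|^2\,dA,\qquad \cK\le\frac Cs .
\end{equation}
For $A\subset\mathcal{N}$, let $Q_A(\beta)$ be the integral of $|\beta|^2$ over the $4$-neighbourhood of $A$. The eigenvalues of this Hermitian form lie in $[0,1]$, and $\tr Q_A\le C|A|/s$ by \eqref{e.mean}.

For a constant $b$, let $\cA$ be the family of connected sets $A\subset\mathcal{N}$ that contain the base-point of a non-contractible loop of length at most $b|A|$. Let $n_X(L)$ be the number of simple closed geodesics on $X$ of length at most $L$.

\begin{lemma}\label{l.cycles}
For a suitable universal constant $b$,
\[
\Theta(\beta)^2\le\frac Cs\max_{A\in\cA}\frac{Q_A(\beta)}{|A|},\qquad \#\{A\in\cA:|A|=k\}\le\frac{C^k\,n_X(bk)}{s}.
\]
\end{lemma}

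\begin{proof}
Let $\eps$ be a small universal constant, and let $\mathcal{V}$ be a maximal $\eps$-separated subset of $T^1X$. To each $u\in\mathcal{V}$ assign a point $x(u)\in\mathcal{N}$ within distance $1$ of its base-point. Lifting to $T^1\mathbb{H}^2$ shows that this map is boundedly many to one. Put $M_x=\sup_{B(x,3)}|\beta|$.

Given a closed geodesic $\alpha$, choose $u_j\in\mathcal{V}$ within $\eps$ of $\alpha'(j)$ for $j=0,1,2,\dots$. Then $|\beta|\le M_{x(u_j)}$ on $\alpha[j,j+1]$. The time-one map of the geodesic flow of $X$ sends $u_j$ to within $C\eps$ of $u_{j+1}$.

By erasing loops, any initial part of this sequence splits into cycles without repetition and a remainder of at most $|\mathcal{V}|$ terms. So the average of $|\beta|$ along $\alpha$ is at most the average of $M_{x(u)}$ over one such cycle $u^1,\dots,u^n$. The set $A=\{x(u^i)\}$ is connected, and $n/C\le|A|\le n$. By the Cauchy--Schwarz inequality and \eqref{e.mean},
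\[
\Big(\frac1n\sum_iM_{x(u^i)}\Big)^2\le\frac C{|A|}\sum_{x\in A}M_x^2\le\frac Cs\,\frac{Q_A(\beta)}{|A|}.
\]

The cycle is a periodic $C\eps$-pseudo-orbit, and it traces a loop of length at most $2n$ in $X$. For small $\eps$, its lift to $T^1\mathbb{H}^2$ is shadowed by a geodesic, and so is unbounded. Hence the loop is non-contractible. Joining it to $x(u^1)$ shows that $A\in\cA$ for a universal $b$. This proves the first inequality.

For the second, suppose that $x\in\mathcal{N}$ is the base-point of a non-contractible loop of length at most $bk$. The shortest such loop is simple, so it is freely homotopic to a simple closed geodesic of length at most $bk$. The distance $r$ from $x$ to this geodesic satisfies $\cosh r\,\sinh(s/2)\le\sinh(bk/2)$. So there are at most $C^kn_X(bk)/s$ such points $x$. In a graph of bounded degree, each point lies in at most $C^k$ connected sets of size $k$.
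\end{proof}

\begin{proposition}\label{p.speed}
We have $\Lambda\le C/\sqrt g$.
\end{proposition}

\begin{proof}
Fix $X$, and let $\beta$ be a standard complex Gaussian vector in $T_X\T$. If the $q_j\in[0,1]$ are the eigenvalues of $Q_A$, then
\[
\mathbb{E}\,e^{Q_A/2}=\prod_j(1-q_j/2)^{-1}\le e^{\tr Q_A}.
\]
Let $\Phi=\max_{A\in\cA}Q_A/|A|$, and let $B$ be a large universal constant. Since $|A|\ge1$ and $\tr Q_A\le C|A|/s$,
\[
\Phi\le\frac Cs+2B+2\log\Big(1+\sum_{A\in\cA}e^{Q_A/2-\tr Q_A-B|A|}\Big).
\]
Let $C_2$ be the constant in the second inequality of Lemma \ref{l.cycles}, and put
\[
V(X)=\sum_{k\ge1}(C_2e^{-B})^k\,n_X(bk).
\]
Jensen's inequality gives
\[
\mathbb{E}\,\Phi\le\frac Cs+2B+2\log\Big(1+\frac{V(X)}s\Big)\le C\Big(\frac1s+V(X)\Big).
\]
The function $\Phi$ is homogeneous of degree two, so its mean over the unit sphere is $\mathbb{E}\,\Phi/N$. By Lemma \ref{l.cycles} and the Cauchy--Schwarz inequality, the mean of $\Theta$ over the unit sphere is at most $CN^{-1/2}(1/s+V(X))$.

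It remains to average over $X$. We use the following estimates for WP volumes from \cite[Section 3]{Mir}:
\begin{gather*}
V_{g,n}(2L_1,\dots,2L_n)\le e^{L_1+\dots+L_n}V_{g,n},\\
V_{g-1,2}+\sum_{0<i<g}V_{i,1}V_{g-i,1}\le CV_g .
\end{gather*}
With Mirzakhani's integration formula, they show that the mean of $n_X(L)$ over $\M$ is at most $C\int_0^Lte^t\,dt$, for all $L$ and $g$. So the mean of $V(X)$ is bounded once $B$ is large. They also show that the systole is less than $t\le1$ with probability at most $Ct^2$, so the mean of $1/s$ is bounded. The proposition now follows from \eqref{e.theta}.
\end{proof}

\subsection*{Proof of Theorem \ref{t.genus}:}
Propositions \ref{p.entropy} and \ref{p.speed} and the inequality $h<d\Lambda$ give
\[
c\sqrt g\le h<(6g-6)\Lambda\le C\sqrt g .
\]
This proves the bounds on $h$ and $\Lambda$. It also gives $h/2\Lambda\ge cg$, so the bounds on the dimension follow from Theorem \ref{t.main}. \qed

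\end{document}
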